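\documentclass{amsart}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumitem}

\newtheorem{theoremO}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Lor}{\mathcal{L}}
\newcommand{\Vol}{\mathcal{V}}
\newcommand{\Seg}{\mathcal{S}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\SLE}{\mathrm{SLE}_4}

\title{Hyperbolic planes of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By the Alexandrov--Fenchel Inequality, the mixed volume $V(K,L,C_3,\ldots,C_n)$ places convex bodies in a hyperbolic space. We ask which configurations of points occur when the dimension and the reference bodies are arbitrary. We prove that the whole hyperbolic plane occurs in the limit, although it does not in any fixed dimension.

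We deduce that every $5\times5$ Lorentzian matrix is a limit of matrices of mixed volumes. So for five bodies, the Alexandrov--Fenchel Inequality gives a complete system of dimension-free inequalities. The proof identifies connection probabilities in the critical four-state Potts model with mixed volumes of polytopes, and uses the recently established conformal invariance of this model.
\end{abstract}

\maketitle

\section{Introduction}

Let $\C=(C_3,\ldots,C_n)$ be a list of convex bodies in $\R^n$. The Alexandrov--Fenchel Inequality says that the mixed volume $V(K,L,\C)$ behaves like a Lorentzian scalar product of $K$ and $L$. Whenever the denominator is positive,
\[
d_\C(K,L)=\operatorname{argch}\frac{V(K,L,\C)}{\sqrt{V(K,K,\C)\,V(L,L,\C)}}
\]
is then the distance between two points of a hyperbolic space. Debin and Fillastre \cite{DF} studied this geometry when all the $C_j$ are the unit ball. They found that convex bodies fill only a thin part of the infinite dimensional hyperbolic space, namely a locally compact convex subset. This may be a feature of the ball. It may also be a sign that mixed volumes obey further inequalities, valid for every $\C$.

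To state the problem precisely, call a symmetric matrix \emph{Lorentzian} if its entries are non-negative and it has at most one positive eigenvalue \cite{BH}. Let $\Lor_m$ be the set of $m\times m$ Lorentzian matrices. Let $\Vol_m$ be the closure of the set of matrices
\begin{equation}\label{eq:matrix}
\big(V(K_i,K_j,C_3,\ldots,C_n)\big)_{1\le i,j\le m},
\end{equation}
where $n\geq2$ and all the convex bodies are arbitrary. The inclusion $\Vol_m\subset\Lor_m$ is the Alexandrov--Fenchel Inequality for the Minkowski combinations of the $K_i$. Equality would mean that every continuous inequality between the numbers \eqref{eq:matrix} which holds in all dimensions is a consequence of it.

Heine \cite{Hei} realized all of $\Lor_3$ by plane bodies, and showed that this is impossible for $\Lor_4$; see also Shephard \cite{She}. Huang, Huh, Micha{\l}ek, Wang and Wang \cite{HHMWW} realized the matrices of $\Lor_4$ with zero diagonal in $\R^4$, which gives $\Vol_4=\Lor_4$. For recent progress on mixed volumes in a fixed dimension, see \cite{Fol}.

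Our first result concerns any number of bodies.

\begin{theoremO}\label{thm:plane}
For every $m$, each matrix of $\Lor_m$ of rank at most $3$ belongs to $\Vol_m$.

Moreover, let $X$ be a compact subset of the hyperbolic plane $\Hy^2$ and let $\epsilon>0$. There are $n$, polytopes $C_3,\ldots,C_n$ and zonotopes $(K_x)_{x\in X}$ in $\R^n$ such that
\[
|d_\C(K_x,K_y)-d_{\Hy^2}(x,y)|\le\epsilon\qquad\text{for all }x,y\in X.
\]
\end{theoremO}

The classical examples point to the opposite conclusion. The Lorentzian product of two ideal points $s,t\in\R$ of $\Hy^2$ is $(s-t)^2$. The mixed area of the plane segments from the origin to $(1,s)$ and to $(1,t)$ is a multiple of $|s-t|$. This is why plane convex bodies carry one of the exotic actions of $PSL(2,\R)$ of Monod and Py \cite{MP,DF}, rather than the standard one. In the plane, the exponent $1$ is imposed by the Pl\"ucker-type inequality of Averkov and Soprunov \cite{AS}. Up to a constant factor, it is imposed in every fixed dimension (Remark~\ref{rem:fixed}). Theorem~\ref{thm:plane} shows that this constraint disappears when the dimension grows.

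Theorem~\ref{thm:plane} is the main step towards the case of five bodies.

\begin{theoremO}\label{thm:five}
We have $\Vol_5=\Lor_5$. Moreover, every matrix of $\Lor_5$ with zero diagonal is a limit of matrices \eqref{eq:matrix} in which the $K_i$ are segments and the $C_j$ are polytopes.
\end{theoremO}

Huh \cite[Section~1.2]{Huh} asked whether these matrices are limits of matrices \eqref{eq:matrix} in which $n=5$, the $K_i$ are the coordinate segments, and $C_3=C_4=C_5$. Theorem~\ref{thm:five} gives a positive answer when the dimension may grow and the reference bodies may differ. It makes no claim about a single body in $\R^5$. We do not know whether $\Vol_m=\Lor_m$ for $m\geq6$.

\bigbreak

The polytopes come from statistical mechanics. Let $G$ be a finite graph with edge set $E$. For $\omega\subset E$, let $k(\omega)$ be the number of connected components, or \emph{clusters}, of the spanning subgraph with edge set $\omega$. Write $u\con v$ if $u$ and $v$ lie in the same cluster. Let $\phi_G$ be the probability measure
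\[
\phi_G(\omega)\ \propto\ 2^{|\omega|}\,4^{k(\omega)}.
\]
This is the self-dual random-cluster measure of the four-state Potts model, which is critical on the square lattice.

\begin{theoremO}\label{thm:graph}
Let $G$ be a connected plane graph, and let $a,v_1,\ldots,v_m,b$ be distinct vertices, met in this order along the outer face. There are segments $I_1,\ldots,I_m$ and a list $\C$ of polytopes in $\R^{4|E|}$ such that, for $i<j$,
\[
V(I_i,I_j,\C)=\phi_G(a\con v_i,\ v_j\con b,\ a\not\con b).
\]
\end{theoremO}

Take for $G$ a rectangle of size $N$ in $\Z^2$. The probability that one large cluster comes to a given boundary point is about $N^{-1}$. The probability that two distinct large clusters come to two given adjacent points is about $N^{-4}$. The exponent $2$ of the hyperbolic plane arises as $4-2\cdot1$.

To obtain these exponents we use the convergence of the interfaces of the model to $\SLE$, in the form given in the recent preprint \cite{OAI}. The conformal invariance of the model was also proved by Averous, Duminil-Copin, He, Lammers and Manolescu \cite{ADHLM}. Theorems~\ref{thm:plane} and \ref{thm:five} depend on this convergence and on the other results quoted in Section~\ref{sec:known}. The proof of Theorem~\ref{thm:graph} is elementary.

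Several ingredients are borrowed. The polytope $P$ of Section~\ref{sec:graph} is an example from \cite[Section~1.1]{Huh}. The passage from clusters to oriented loops is due to Baxter, Kelland and Wu \cite{BKW}. Cai, Liu and Lu \cite{CLL} observed that the triangle inequalities between six-vertex weights are preserved by gluing, which is the four-point form of the Lorentzian property used here. The straightening argument of Section~\ref{sec:plane} is a simple case of coarse differentiation \cite{EFW}.

We end the article with a question about higher dimensional hyperbolic spaces.

\section{Matrices of mixed volumes}

\subsection{Mixed volumes}

A convex body is a non-empty compact convex set, and a segment may be reduced to a point. We normalize the mixed volume by $V([0,e_1],\ldots,[0,e_n])=1$. It is symmetric, non-negative and Minkowski multilinear, and it has the following properties \cite{Sch}.
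\begin{enumerate}[label={V\arabic*)},nolistsep]
\item\label{V:zero} It vanishes if $k+1$ of the bodies lie in a subspace of dimension $k$.
\item\label{V:prod} If $k$ bodies lie in $\R^k$ and $l$ bodies lie in $\R^l$, their mixed volume in $\R^k\oplus\R^l$ is the product of the two mixed volumes.
\item\label{V:proj} In $\R^4$ and for $i\neq j$, $V([0,e_i],[0,e_j],P,P)$ is twice the area of the projection of $P$ along $e_i$ and $e_j$.
\end{enumerate}

Let $\Seg_m\subset\Vol_m$ be the closure of the set of matrices \eqref{eq:matrix} in which the $K_i$ are segments and the $C_j$ are polytopes, and let $\Seg=\bigcup_m\Seg_m$. The matrices of $\Seg$ are Lorentzian and have zero diagonal. By removing, repeating and dilating segments, we get the following.

\begin{fact}\label{fact:stable}
$\Seg$ is stable under taking principal submatrices, under repeating an index, and under the rescalings $p_{ij}\mapsto s_is_jp_{ij}$ with $s_i\geq0$.
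\end{fact}

\subsection{Lorentzian matrices}

Let $p\in\Lor_m$ have rank $r\geq1$. Then $\R^m/\ker p$ is a Minkowski space of signature $(1,r-1)$, and $p_{ij}=\langle F_i,F_j\rangle$, where the $F_i$ are the images of the basis vectors. The vector $w=\sum F_i$ is timelike, $\langle F_i,F_i\rangle\geq0$ and $\langle F_i,w\rangle\geq0$. So the $F_i$ lie in the closed future cone.

\begin{lemma}\label{lem:null}
If $r\geq2$, then $p=Ap'A^{T}$, where $A$ has non-negative entries and $p'\in\Lor_m$ has rank $r$ and zero diagonal. In particular, $p\in\Vol_m$ as soon as $p'\in\Seg_m$.
\end{lemma}

\begin{proof}
Suppose that $F_i$ is timelike, and choose $F_j$ not proportional to $F_i$. Let $s$ be the largest number such that $F_i-sF_j$ is in the closed future cone. This vector is null. If we substitute it for $F_i$, the span of the family is unchanged, and the convex cone it generates grows. After at most $m$ steps all the vectors are null. The last assertion follows by taking Minkowski combinations of the segments.
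\end{proof}

Matrices of rank at most $1$ are realized by homothetic discs. So it is enough to consider matrices with zero diagonal, that is, configurations of ideal points.

\begin{lemma}\label{lem:triangle}
Let $p$ be Lorentzian with zero diagonal, and let $*$ be an index such that $p_{i*}>0$ for all $i\neq*$. Then
\begin{equation}\label{eq:d}
d(i,j)=\left(\frac{p_{ij}}{p_{i*}\,p_{j*}}\right)^{1/2}
\end{equation}
satisfies the triangle inequality on the indices different from $*$.
\end{lemma}

\begin{proof}
The differences of the vectors $F_i'=F_i/p_{i*}$ are orthogonal to the null vector $F_*$. The form is negative semi-definite on $F_*^\perp$, and $-\langle F'_i-F'_j,F'_i-F'_j\rangle=2d(i,j)^2$.
\end{proof}

\begin{remark}\label{rem:fixed}{\rm
The dimension must be unbounded in Theorem~\ref{thm:plane}. By John's Theorem and Barvinok's estimate for ellipsoids \cite{Bar}, squares of mixed volumes in $\R^n$ agree with mixed discriminants up to a factor depending only on $n$. Matrices of mixed discriminants are Lorentzian, by Alexandrov's inequality. So for a limit of matrices \eqref{eq:matrix} with fixed $n$, Lemma~\ref{lem:triangle} gives $d(0,k)^2\le c_n\sum_{i<k}d(i,i+1)^2$. For $k>c_n$, this fails for the rank $3$ matrix $p_{ij}=(i-j)^2$, $p_{i*}=1$, $p_{**}=0$.
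}\end{remark}

\section{The polytopes of a plane graph}\label{sec:graph}

\subsection{A polytope in $\R^4$}

Let $J_h=[0,e_h]\subset\R^4$ and
\[
P=\operatorname{conv}\big((J_1+J_3)\cup(J_2+J_4)\big).
\]
The projections of $P$ along $e_1,e_3$ and along $e_2,e_4$ are unit squares. The four other coordinate projections onto planes are triangles of area $\frac12$. Say that a set \emph{splits} a pairing if it contains exactly one element of each pair. By \ref{V:proj},
\begin{equation}\label{eq:vertex}
V(J_h,J_{h'},P,P)=\mathbf 1\big[\{h,h'\}\text{ splits }12|34\big]+\mathbf 1\big[\{h,h'\}\text{ splits }14|23\big].
\end{equation}

\subsection{Proof of Theorem~\ref{thm:graph}}

The medial graph of $G$ has one four-valent vertex for each edge of $G$. It has one edge for each \emph{corner} of $G$, that is, for each angle between two consecutive edges at a vertex. So there are $2|E|$ corners and $4|E|$ medial half-edges. We index the coordinates of $\R^{4|E|}$ by the half-edges $h$, and set $J_h=[0,e_h]$.

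For $e\in E$, number the four half-edges at $e$ in cyclic order, and let $P_e$ be the copy of $P$ in the corresponding $\R^4$. For a corner $c$ with half-edges $c',c''$, let $Q_c$ be the square $J_{c'}+J_{c''}$. Choose corners $c_a,c_1,\ldots,c_m,c_b$ of the outer face, in this cyclic order, at the vertices $a,v_1,\ldots,v_m,b$. Set
\[
I_i=J_{c_i'},\qquad \C=\big((P_e,P_e)_{e\in E},\ (Q_c)_{c\neq c_a,c_b}\big).
\]
The list $\C$ has $4|E|-2$ members, as required.

Fix $i<j$, and expand $V(I_i,I_j,\C)$ by linearity in each $Q_c$. Terms with a repeated segment vanish. We are left with a sum over the sets $S$ of half-edges which contain
\begin{itemize}[nolistsep]
\item both halves of $c_i$ and of $c_j$ (we call these corners \emph{full}),
\item no half of $c_a$ or of $c_b$ (we call these corners \emph{empty}),
\item exactly one half of every other corner.
\end{itemize}
By \ref{V:zero}, \ref{V:prod} and \eqref{eq:vertex}, the term indexed by $S$ is the number of ways to choose, at each medial vertex, a non-crossing pairing which is split by $S$.

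Choosing a non-crossing pairing at each medial vertex amounts to choosing $\omega\subset E$. The pairings join the medial edges into disjoint loops, which are the boundary curves of a thin neighborhood of the spanning subgraph with edge set $\omega$. By Euler's Formula there are $\ell(\omega)=2k(\omega)+|\omega|-v$ loops, where $v$ is the number of vertices of $G$. Hence $\phi_G(\omega)$ is proportional to $2^{\ell(\omega)}$.

We now fix $\omega$ and count the sets $S$, loop by loop. Travel along a loop, and record at each corner whether its first half-edge is in $S$. This record is the same at an ordinary corner and at the next corner. It must be ``yes'' at a full corner, and it then becomes ``no''. It must be ``no'' at an empty corner, and it then becomes ``yes''. So a loop with only ordinary corners contributes a factor $2$. Any other loop contributes $1$ if full and empty corners alternate along it, and $0$ otherwise.

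Two corners of the outer face lie on the same loop if and only if their vertices lie in the same cluster. Such corners occur along that loop in the same cyclic order as along the outer face. The order $c_a,c_i,c_j,c_b$ is not alternating, and by planarity two distinct clusters cannot contain $\{a,v_j\}$ and $\{v_i,b\}$. So $\omega$ contributes only if $a\con v_i$, $v_j\con b$ and $a\not\con b$, and it then contributes $2^{\ell(\omega)-2}$. This proves the formula up to a positive factor independent of $i$ and $j$, which we absorb by dilating one member of $\C$.\qed

\section{Large rectangles}\label{sec:rect}

We identify a rectangle with the subgraph of $\Z^2$ that it contains, and an integer $x$ with the vertex $(x,0)$. Let $G_N=[-2N,4N]\times[0,N]$, $a=-N$ and $b=3N$. For $0\le i<j\le2N$, let
\[
p_{ij}=p_{ji}=\phi_{G_N}(a\con i,\ j\con b,\ a\not\con b),\qquad p_{ii}=0.
\]
By Theorem~\ref{thm:graph}, $p\in\Seg$. The aim of this section is the following estimate.

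\begin{proposition}\label{prop:rect}
Let $\epsilon>0$. For $N$ large enough and $0\le i\le N$,
\[
p_{i,i+1}\le N^{-6+\epsilon},\qquad\text{and}\qquad N^{-4-\epsilon}\le p_{ij}\le N^{-4+\epsilon}\quad\text{if } i+N\le j\le2N.
\]
\end{proposition}

The letters $c,C$ denote positive constants, which are absolute unless otherwise stated. We ignore roundings and displacements by one lattice spacing.

\subsection{Known results}\label{sec:known}

Edges of $\omega$ are \emph{open} and the others are \emph{closed}. A \emph{dual path} is a path of the dual lattice which crosses only closed edges. A \emph{boundary condition} $\xi$ is a partition of a set of vertices. The measure $\phi_G^\xi$ is defined like $\phi_G$, except that vertices in the same class are identified (\emph{wired}) before clusters are counted. The free condition is denoted by $0$, and the one with a single class by $1$.

\begin{enumerate}[label={R\arabic*)},nolistsep]
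\item\label{R:fkg} Increasing functions are positively correlated under $\phi^\xi_G$ \cite{Gri}.
\item\label{R:markov} Given the states of some edges, the other edges follow the measure with the induced boundary condition. Wiring more vertices increases the measure stochastically \cite{Gri}.
\item\label{R:rsw} Let $\rho>0$. For any boundary condition on $[-s,(\rho+1)s]\times[-s,2s]$, the rectangle $[0,\rho s]\times[0,s]$ is crossed horizontally by an open path with probability at least $c(\rho)>0$. The same holds for dual paths \cite{DST}.
\end{enumerate}
As usual, these properties give open and dual circuits with probability at least $c$ in annuli of bounded shape.

Let $D$ be a Jordan polygon with horizontal and vertical sides, whose boundary is cut into two arcs by two marked points. On the lattice approximation of $rD$, wire one arc and leave the other free. This is the \emph{Dobrushin condition}. The \emph{interface} is the medial path between the marked points. It separates the vertices joined to the wired arc by open paths from the faces joined to the free arc by dual paths.

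\begin{theorem}[\cite{OAI}]\label{thm:sle}
As $r\to\infty$, the interface divided by $r$ converges in law to the chordal $\SLE$ of $D$ between the marked points, for the uniform distance on curves up to reparametrization.
\end{theorem}

We need three estimates on the chordal $\SLE$ curve $\eta$ from $0$ to $\infty$ in the upper half-plane. Here $B(z,\delta)$ is a disc, $\rho\in(0,1)$ is fixed and $\delta$ is small.
\begin{enumerate}[label={S\arabic*)},nolistsep]
\item\label{S:one} The probability that $\eta$ meets $B(1,\delta)$ is at most $C\delta$ \cite{AK}.
\item\label{S:four} The probability that $\eta$ meets $B(1,\delta)$, then leaves $B(1,\rho)$, and then meets $B(1,\delta)$ again, is at most $C(\rho)\delta^4$. This is the boundary four-arm estimate of \cite{GNQ}.
\item\label{S:bulk} The probability that $\eta$ meets $B(z,\rho\operatorname{Im}z)$ is at least $c(\rho)\sin\arg z$ \cite{Bef}.
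\end{enumerate}

\subsection{Comparison of boundary conditions}

Let $\Lambda_r=[-r,r]\times[0,r]$. The half-annulus $A(r,R)$ is the graph formed by the edges of $\Lambda_R$ which are not in $\Lambda_r$. Its \emph{inner side} consists of the left, top and right sides of $\Lambda_r$, and its \emph{outer side} consists of those of $\Lambda_R$. We write $\phi^{\xi,\zeta}$ for the measure on $A(r,R)$ with condition $\xi$ on the outer side and $\zeta$ on the inner side. The two parts of the boundary on the horizontal axis are always free. Note that $\phi^{1,0}$ is a Dobrushin measure, with marked points $\pm R$.

The following lemma is a form of the classical mixing property.

\begin{lemma}\label{lem:mixing}
Let $R\geq8r$. Let $\mathcal E$ be an event on $A(r,R)$ which is increasing in the edges of $A(R/2,R)$ and decreasing in the edges of $A(r,2r)$. Then $\phi^{\xi,\zeta}(\mathcal E)\le C\phi^{1,0}(\mathcal E)$ for all $\xi,\zeta$.
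\end{lemma}

\begin{proof}
Let $Z(\xi,\zeta)$ be the normalizing constant of the measure on $A(s,2s)$. We first show that
\begin{equation}\label{eq:Z}
1\le\frac{Z(\xi,\zeta)\,Z(0,0)}{Z(\xi,0)\,Z(0,\zeta)}\le C.
\end{equation}
Let $k^{\xi,\zeta}$ be the number of clusters after wiring, and let $\mathbb E$ be the expectation for $\phi^{0,0}$. Set
\[
f=4^{k^{\xi,0}-k},\qquad g=4^{k^{0,\zeta}-k},\qquad h=4^{k^{\xi,\zeta}-k}.
\]
The ratio in \eqref{eq:Z} is $\mathbb E h/(\mathbb Ef\,\mathbb Eg)$. The number of clusters is supermodular, so $f$ and $g$ are increasing and $h\geq fg$. The lower bound follows from \ref{R:fkg}.

Let $\mathcal D$ be the event that no open path joins the two sides. On $\mathcal D$ we have $h=fg$. Reveal the clusters which meet the outer side; this determines $f$ and $\mathcal D$. On $\mathcal D$, the function $g$ is unchanged if we close all the revealed edges. The other edges follow a free measure, which is dominated by the restriction of $\phi^{0,0}$. Therefore
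\[
\phi^{\xi,\zeta}(\mathcal D)\,\mathbb Eh=\mathbb E[fg\mathbf 1_{\mathcal D}]\le\mathbb Ef\,\mathbb Eg .
\]
By \ref{R:markov}, $\phi^{\xi,\zeta}$ is dominated by the restriction of the wired measure on the full annulus $[-2s,2s]^2\setminus[-s,s]^2$. The latter has a dual circuit with probability at least $c$, so $\phi^{\xi,\zeta}(\mathcal D)\geq c$. This proves \eqref{eq:Z}.

By \eqref{eq:Z} with $s=R/2$, replacing $\xi$ by $1$ changes the probability of each configuration on $A(r,R/2)$ by a bounded factor. Given such a configuration, $\mathcal E$ is increasing, so its conditional probability can only grow. Hence $\phi^{\xi,\zeta}(\mathcal E)\le C\phi^{1,\zeta}(\mathcal E)$. The same argument, with $s=r$ and conditioning on $A(2r,R)$, replaces $\zeta$ by $0$.
\end{proof}

\subsection{Upper bounds}

Let $\nu(r,R)$ be the number of clusters of the restriction of $\omega$ to $A(r,R)$ which meet both sides. We call them \emph{crossing clusters}. No wiring is used to define them.

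\begin{lemma}\label{lem:arms}
For every large $M$ there is $r_0(M)$ such that, for $r\geq r_0(M)$, $R=Mr$ and all $\xi,\zeta$,
\[
\phi^{\xi,\zeta}(\nu(r,R)\geq1)\le CM^{-1},\qquad \phi^{\xi,\zeta}(\nu(r,R)\geq2)\le CM^{-4}.
\]
The constant $C$ does not depend on $M$.
\end{lemma}

\begin{proof}
We first uniformize the polygon $D=\Lambda_M\setminus\Lambda_1$. Let $g$ be the conformal map from the upper half-plane minus $\Lambda_1$ onto the upper half-plane, with $g(z)-z\to0$ at infinity. It moves points by a bounded distance. The double of $g(D)$ across the real axis is symmetric in both axes, contains $B(0,M/2)$ and is contained in $B(0,2M)$. Map it onto the unit disc, fixing $0$ with positive derivative, and then apply $w\mapsto(1+w)^2/(1-w)^2$ to the upper half-disc.

We obtain a conformal map from $D$ onto the upper half-plane which sends $-M,M$ to $0,\infty$. By the Schwarz Lemma, it sends $D\cap\Lambda_3$ into $B(1,C/M)$ and $D\setminus\Lambda_{M/3}$ outside $B(1,c)$.

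\smallskip
\emph{One cluster.} If $\nu(r,R)\geq1$, then $\nu(2r,R)\geq1$, and Lemma~\ref{lem:mixing} applies to this last event. Under $\phi^{1,0}$, it forces the interface to meet $\Lambda_{2r}$. So the first estimate follows from Theorem~\ref{thm:sle} and \ref{S:one}.

\smallskip
\emph{Four clusters.} Reveal one by one the clusters of the vertices of the inner side. At each stage, the unrevealed edges are dominated by the measure in which both sides are wired together into a single class. This measure is at most $4\phi^{1,1}$. So at each stage, the conditional probability of finding one more crossing cluster is at most $C/M$. Hence
\begin{equation}\label{eq:four}
\phi^{\xi,\zeta}(\nu(r,R)\geq4)\le CM^{-4}.
\end{equation}

\smallskip
\emph{Two clusters.} Let $\mathcal B(r,R)$ be the event that there are
\begin{itemize}[nolistsep]
\item a dual path $\gamma$ joining the two sides of $A(r,R/2)$, and
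\item two open paths joining the two sides of $A(2r,R)$, whose inner endpoints are separated by $\gamma$ in $A(r,R/2)$.
\end{itemize}
Lemma~\ref{lem:mixing} applies to this event. Under $\phi^{1,0}$, the path $\gamma$ is joined to the free arc and the two open paths are joined to the wired arc. So $A(2r,R/2)$ is crossed, from left to right, by the free boundary, an open path, a piece of $\gamma$, an open path and the free boundary. The interface separates each of these five from the next, so it crosses $A(2r,R/2)$ at least four times. In particular it meets $\Lambda_{2r}$, then reaches the outer side of $\Lambda_{R/2}$, and then meets $\Lambda_{2r}$ again. By Theorem~\ref{thm:sle} and \ref{S:four},
\begin{equation}\label{eq:B}
\phi^{\xi,\zeta}(\mathcal B(r,R))\le CM^{-4}.
\end{equation}

Each crossing cluster of $A(r,R)$ contains a crossing cluster of $A(2r,R/2)$. Suppose that $\nu(r,R)=\nu(2r,R/2)\geq2$. Then each crossing cluster $U$ of $A(r,R)$ contains exactly one, say $U'$. Now $U$ contains an open crossing of $A(2r,R)$, whose inner endpoint must lie in $U'$. It also contains an open crossing of $A(r,R/2)$, which must meet $U'$. So two different clusters $U$ give inner endpoints lying in two different crossing clusters of $A(r,R/2)$. These are separated by a dual crossing, and $\mathcal B(r,R)$ holds.

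Finally, the numbers $\nu_l=\nu(2^lr,2^{-l}R)$ satisfy $\nu_0\le\nu_1\le\nu_2$. If $\nu_0\geq2$, then $\nu_0=\nu_1$, or $\nu_1=\nu_2$, or $\nu_2\geq4$. So one of the events $\mathcal B(r,R)$, $\mathcal B(2r,R/2)$ and $\{\nu_2\geq4\}$ holds. We conclude by \ref{R:markov}, \eqref{eq:four} and \eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of the upper bounds in Proposition~\ref{prop:rect}]
Take $M$ so large that the constant of Lemma~\ref{lem:arms} is at most $M^{\epsilon/5}$, and let $r_l=r_0(M)M^l$. Let $L$ be the largest integer with $r_L\le N/4$. Around each of $a,i,j,b$, consider the translates of the half-annuli $A(r_l,r_{l+1})$, $0\le l<L$. By \ref{R:markov}, Lemma~\ref{lem:arms} applies to each of them, conditionally on all the other edges of $G_N$.

If $j\geq i+N$, these $4L$ half-annuli have disjoint edge sets, and each one has a crossing cluster on the event defining $p_{ij}$. So $p_{ij}\le(C/M)^{4L}$.

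If $j=i+1$, the half-annuli around $a$ and $b$ have a crossing cluster, and those around $i$ have two. So $p_{i,i+1}\le(C/M)^{2L}(C/M^4)^L$.

Since $M^L\geq c(M)N$, both bounds follow for large $N$.
\end{proof}

\subsection{Lower bounds}

\begin{lemma}\label{lem:lower}
Let $\epsilon>0$. For $N$ large enough, $N\le y-x\le2N$ and $H=[x-N/4,y+N/4]\times[0,N]$, we have $\phi_H(x\con y)\geq N^{-2-\epsilon}$.
\end{lemma}

\begin{proof}
We may assume that $x=0$. Let
\[
W_r=[-r,r]\times[r,3r],\qquad W_r^+=[-\tfrac32r,\tfrac32r]\times[\tfrac12r,\tfrac72r].
\]
For large $M$, consider $\Lambda_M$ with its top side wired. A conformal map onto the upper half-plane, sending the top corners to $0,\infty$ and the origin to $1$, has the form $f(z/M)$. Here $f$ is analytic near $0$, with $f'(0)>0$. So the image of $W_1$ contains a disc $B(z,c\operatorname{Im}z)$ with $\sin\arg z\geq c/M$. By Theorem~\ref{thm:sle} and \ref{S:bulk}, for $r\geq r_0(M)$, the Dobrushin measure of $\Lambda_{Mr}$ joins $W_r$ to the top side with probability at least $c/M$.

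For $Mr\le N/8$, let $\mathcal T_r$ be the event that an open circuit in $W^+_{Mr}\setminus W_{Mr}$ surrounds $W_{Mr}$ and is joined to $W_r$ by an open path. We claim that $\phi_H(\mathcal T_r)\geq c/M$.

Such a circuit exists with probability at least $c$. Condition on the innermost one, $\Gamma$, and on the edges inside it. The top side of $\Lambda_{Mr}$ lies inside $\Gamma$. So by \ref{R:markov}, on the edges of $\Lambda_{Mr}$ outside $\Gamma$, the conditional measure dominates the Dobrushin measure. Any path from $W_r$ to the top side meets $\Gamma$, and the claim follows.

Now fix $M$ with $c\geq M^{-\epsilon/3}$, let $r_l=r_0(M)M^l$, and let $L$ be the largest integer with $r_L\le N/8$. Consider the following increasing events:
\begin{itemize}[nolistsep]
\item all the edges of $\Lambda_{3r_0}$ are open, and $\mathcal T_{r_l}$ holds for $0\le l<L$;
\item the same events, translated to $y$;
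\item an open path crosses $[x,y]\times[r_L,3r_L]$ horizontally.
\end{itemize}
Together they imply $x\con y$, because a path from $W_r$ to the outside of $W_r^+$ meets every circuit which surrounds $W_r$ in $W_r^+$. By \ref{R:fkg} and \ref{R:rsw}, they hold together with probability at least $c(M)(c/M)^{2L}\geq c(M)N^{-2-2\epsilon/3}$.
\end{proof}

\begin{proof}[Proof of the lower bound in Proposition~\ref{prop:rect}]
Let $G'$ be the part of $G_N$ to the left of the abscissa $i+N/4$, and $G''$ the part to the right of $j-N/4$. Both $i-a$ and $b-j$ lie in $[N,2N]$. By \ref{R:fkg}, \ref{R:markov} and Lemma~\ref{lem:lower}, with probability at least $N^{-4-\epsilon/2}$ we have $a\con i$ within $G'$ and $j\con b$ within $G''$.

Given the configuration on $G'\cup G''$, the other edges are dominated by the restriction of the wired measure on $[i+N/4,j-N/4]\times[-N,2N]$. The width of this rectangle is at least $N/2$. By \ref{R:rsw}, with conditional probability at least $c$ a dual path separates $G'$ from $G''$, and then $a\not\con b$.
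\end{proof}

\section{Embedding of the hyperbolic plane}\label{sec:plane}

\begin{proposition}\label{prop:line}
For every $k\geq2$, the matrix $\big((u-v)^2\big)_{0\le u,v\le k}$ belongs to $\Seg$.
\end{proposition}

\begin{proof}
Let $\epsilon>0$ and $N=k^L$, with $L$ large. Take the matrix $p$ of Section~\ref{sec:rect} and the index $*=2N$, and define $d$ on $\{0,\ldots,N\}$ by \eqref{eq:d}. By Fact~\ref{fact:stable}, the matrix $d^2$ belongs to $\Seg$. By Proposition~\ref{prop:rect},
\[
d(i,i+1)^2\le N^{2+3\epsilon},\qquad d(0,N)^2\geq N^{4-3\epsilon}.
\]
For $0\le l\le L$, let
\[
\mu_l=k^{-l}\max_{0\le j<k^{L-l}}d\big(jk^l,(j+1)k^l\big).
\]
By Lemma~\ref{lem:triangle}, $\mu_0\geq\cdots\geq\mu_L>0$. The two estimates above give $\mu_L\geq k^{-3\epsilon L}\mu_0$. So $\mu_{l+1}\geq k^{-3\epsilon}\mu_l$ for some $l$.

Take an interval of length $k^{l+1}$ which realizes $\mu_{l+1}$, and cut it into $k$ equal parts by points $x_0<\cdots<x_k$. Let $\delta(u,v)=d(x_u,x_v)/(k^l\mu_l)$. Then $\delta(u,u+1)\le1$ and $\delta(0,k)\geq k^{1-3\epsilon}$. The triangle inequality gives
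\[
|u-v|-(k-k^{1-3\epsilon})\le\delta(u,v)\le|u-v|.
\]
The matrix $\delta^2$ belongs to the closed set $\Seg_{k+1}$, and we let $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{prop:rank3}
Every Lorentzian matrix with zero diagonal and rank at most $3$ belongs to $\Seg$.
\end{proposition}

\begin{proof}
Such a matrix is the Gram matrix of vectors on the future light cone of $\R^{1,2}$. Identify $\R^{1,2}$ with the symmetric $2\times2$ matrices, with quadratic form $2\det$. The vectors are then $w_iw_i^T$ with $w_i\in\R^2$, and the entries are $\det(w_i,w_j)^2$. By density we may assume that $w_i=s_i(1,t_i)$ with $t_i$ rational. The entries become $s_i^2s_j^2(t_i-t_j)^2$, and we conclude by Proposition~\ref{prop:line} and Fact~\ref{fact:stable}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:plane}]
The first assertion follows from Proposition~\ref{prop:rank3} and Lemma~\ref{lem:null}.

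For the second, view $X$ in the hyperboloid of $\R^{1,2}$. It lies in an ideal polygon, whose vertices are given by null vectors $F_1,\ldots,F_m$. Write each $x\in X$ as $\sum a_i(x)F_i$ with $a_i(x)\geq0$. The coefficients are bounded, because $X$ is compact. By Proposition~\ref{prop:rank3}, there are segments $I_i$ and polytopes $\C$ such that $V(I_i,I_j,\C)$ is as close as we wish to $\langle F_i,F_j\rangle$. Let $K_x=\sum a_i(x)I_i$. Then $V(K_x,K_y,\C)$ is uniformly close to $\langle x,y\rangle=\cosh d_{\Hy^2}(x,y)$.
\end{proof}

\section{Five convex bodies}

\subsection{A deformation of $\Seg$}

Let $p$ be a symmetric matrix with zero diagonal, and let $\lambda\geq0$. Define $T_\lambda p$ by multiplying $p_{1k}+p_{2k}$ by $\lambda$ and keeping $p_{1k}-p_{2k}$ fixed, for each $k\geq3$. The other entries, including $p_{12}$, are unchanged. Note that $T_\lambda T_\mu=T_{\lambda\mu}$.

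\begin{lemma}\label{lem:flow}
If $p\in\Seg$ and $\lambda\geq1$, then $T_\lambda p\in\Seg$.
\end{lemma}

\begin{proof}
Write $\lambda=1+2\theta$. Let $g$ be the symmetric $4\times4$ matrix with zero diagonal and
\[
g_{12}=g_{34}=1,\qquad g_{13}=g_{24}=1+\theta,\qquad g_{14}=g_{23}=\theta .
\]
Its kernel contains $(1,-1,1,-1)$. Its leading $3\times3$ block has zero trace and non-negative determinant, hence at most one positive eigenvalue. So $g$ is Lorentzian of rank at most $3$, and $g\in\Seg$ by Proposition~\ref{prop:rank3}.

Suppose first that $p$ is realized by segments $I_i$ and polytopes $\C$ in $\R^n$, and that $g$ is realized by segments $J_i$ and polytopes $\C'$ in $\R^{n'}$. In $\R^n\oplus\R^{n'}$, take the segments $J_4,J_3,I_3,\ldots,I_m$ and the reference list $(\C,\C',I_1+J_1,I_2+J_2)$. By \ref{V:zero} and \ref{V:prod}, the resulting matrix $p'$ satisfies, for $k,l\geq3$,
\begin{align*}
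p'_{12}&=g_{34}\,p_{12},& p'_{1k}&=g_{24}\,p_{1k}+g_{14}\,p_{2k},\\
p'_{kl}&=g_{12}\,p_{kl},& p'_{2k}&=g_{23}\,p_{1k}+g_{13}\,p_{2k}.
\end{align*}
Thus $p'=T_\lambda p$. These formulas are continuous in $p$ and $g$, so the general case follows by approximation.
\end{proof}

\begin{fact}\label{fact:kernel}
If $pz=0$ and $z_1+z_2=0$, then $(T_\lambda p)z=0$ for all $\lambda$.
\end{fact}

\begin{proof}
Let $s_k=p_{1k}+p_{2k}$. Up to the factor $(\lambda-1)/2$, the coordinate of $(T_\lambda p-p)z$ with index $k\geq3$ is $s_k(z_1+z_2)=0$. The first two coordinates are
\[
\sum_{k\geq3}s_kz_k=(pz)_1+(pz)_2-p_{12}(z_1+z_2)=0.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:five}}

By Lemma~\ref{lem:null}, it suffices to show that every $p\in\Lor_m$ with zero diagonal belongs to $\Seg$, for $m\le5$. We use induction on $m$, and then on the rank $r$. The case $r\le3$ is Proposition~\ref{prop:rank3}, so let $r\geq4$.

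If $p_{ij}=0$ for some $i\neq j$, the null vectors $F_i$ and $F_j$ are orthogonal. Then one is a non-negative multiple of the other, and we conclude by induction on $m$ and Fact~\ref{fact:stable}. So assume that all the off-diagonal entries are positive.

As $m\le5$, the kernel of $p$ has dimension at most $1$. If it is spanned by $z\neq0$, then $z$ has coordinates of both signs. After reordering and rescaling, we may assume that $z_1=1$ and $z_2=-1$. By Fact~\ref{fact:kernel}, in all cases $T_\lambda p$ has rank at most $r$ for every $\lambda$.

We run the deformation backwards. Let $\lambda_0$ be the largest $\lambda\in[0,1]$ such that $T_\lambda p$ has rank less than $r$ or has a vanishing off-diagonal entry. It exists, because the entries of $T_0p$ in positions $(1,3)$ and $(2,3)$ have sum zero. For $\lambda_0<\lambda\le1$, the off-diagonal entries stay positive and the rank stays equal to $r$, so the signature does not change. Hence $p'=T_{\lambda_0}p$ is Lorentzian.

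We have $\lambda_0>0$. Otherwise $p'_{1k}=p'_{2k}=0$ for all $k\geq3$, while $p'_{12}>0$ and $p'_{34}>0$, and $p'$ would have two positive eigenvalues.

The matrix $p'$ has rank less than $r$ or a vanishing off-diagonal entry, so $p'\in\Seg$ by induction. By Lemma~\ref{lem:flow}, $p=T_{1/\lambda_0}\,p'$ belongs to $\Seg$.\qed

\section{Higher dimensional hyperbolic spaces}

The proof of Theorem~\ref{thm:five} stops at six generic ideal points of $\Hy^3$. Their Gram matrix has a two dimensional kernel, which the deformations $T_\lambda$ do not preserve. The construction of Section~\ref{sec:rect} uses the boundary of a plane domain, and produces circles rather than spheres. On the other hand, intersection matrices of nef divisors on projective surfaces are dense in $\Lor_m$ up to scaling, for every $m$; see \cite{HHMWW,Huh}. So an obstruction, if there is one, is specific to convex bodies.

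\begin{question}
Does the matrix $\big(|z_i-z_j|^2\big)$ belong to $\Vol_m$ for all $z_1,\ldots,z_m\in\R^2$? Is $\Vol_m=\Lor_m$ for every $m$?
\end{question}

\begin{footnotesize}
\begin{thebibliography}{99}

\bibitem{AK} T.~Alberts and M.~Kozdron. Intersection probabilities for a chordal SLE path and a semicircle. \emph{Electron. Commun. Probab.} 13, 2008.

\bibitem{AS} G.~Averkov and I.~Soprunov. Pl\"ucker-type inequalities for mixed areas and the Bezout mixed volume conjecture. \emph{Int. Math. Res. Not.}, 2023.

\bibitem{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu. Conformal invariance of the planar four-state Potts model and its random-cluster representation. arXiv:2610.08507.

\bibitem{Bar} A.~Barvinok. Computing mixed discriminants, mixed volumes, and permanents. \emph{Discrete Comput. Geom.} 18, 1997.

\bibitem{BKW} R.~J. Baxter, S.~B. Kelland and F.~Y. Wu. Equivalence of the Potts model or Whitney polynomial with an ice-type model. \emph{J. Phys. A} 9, 1976.

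\bibitem{Bef} V.~Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36, 2008.

\bibitem{BH} P.~Br\"and\'en and J.~Huh. Lorentzian polynomials. \emph{Ann. of Math.} 192, 2020.

\bibitem{CLL} J.-Y. Cai, T.~Liu and P.~Lu. Approximability of the six-vertex model. In \emph{Proceedings of SODA}, 2019.

\bibitem{DF} C.~Debin and F.~Fillastre. Hyperbolic geometry of shapes of convex bodies. arXiv:1806.09524.

\bibitem{DST} H.~Duminil-Copin, V.~Sidoravicius and V.~Tassion. Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. \emph{Comm. Math. Phys.} 349, 2017.

\bibitem{EFW} A.~Eskin, D.~Fisher and K.~Whyte. Coarse differentiation of quasi-isometries I. \emph{Ann. of Math.} 176, 2012.

\bibitem{Fol} C.~Folkerts. The Heine--Shephard problem. arXiv:2612.47584.

\bibitem{GNQ} Y.~Gao, P.~Nolin and W.~Qian. Up-to-constants estimates on four-arm events for simple conformal loop ensembles. arXiv:2504.06202.

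\bibitem{Gri} G.~Grimmett. \emph{The random-cluster model}. Springer, 2006.

\bibitem{Hei} R.~Heine. Der Wertvorrat der gemischten Inhalte von zwei, drei und vier ebenen Eibereichen. \emph{Math. Ann.} 115, 1938.

\bibitem{HHMWW} D.~Huang, J.~Huh, M.~Micha{\l}ek, B.~Wang and S.~Wang. Realizations of homology classes and projection areas. arXiv:2505.08881.

\bibitem{Huh} J.~Huh. Volume polynomials. arXiv:2601.13249.

\bibitem{MP} N.~Monod and P.~Py. An exotic deformation of the hyperbolic space. \emph{Amer. J. Math.} 136, 2014.

\bibitem{OAI} OpenAI. Conformal limits of critical square-lattice random-cluster interfaces. Preprint, October 2026, github.com/openai/math.

\bibitem{Sch} R.~Schneider. \emph{Convex bodies: the Brunn--Minkowski theory}. Second edition, Cambridge University Press, 2014.

\bibitem{She} G.~C. Shephard. Inequalities between mixed volumes of convex sets. \emph{Mathematika} 7, 1960.

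\end{thebibliography}
\end{footnotesize}

\end{document}
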